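\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\G}{\mathsf G}
\newcommand{\cs}{\mathsf c}
\newcommand{\Sn}{\mathsf S}
\newcommand{\HH}{\mathcal H}

\begin{document}

\title[Non-axisymmetric stationary black holes]
{NON-AXISYMMETRIC STATIONARY BLACK HOLES IN MELVIN'S MAGNETIC UNIVERSE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
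By Hawking's rigidity theorem, analytic, asymptotically flat, stationary electrovacuum black holes are axisymmetric. We prove that this conclusion fails for black holes immersed in a uniform magnetic field. For every large integer $m$ we construct $m$-fold symmetric stationary black holes of the four-dimensional source-free Einstein--Maxwell equations, with zero cosmological constant, which are asymptotic to Melvin's universe and have exactly one Killing field. They bifurcate from the Ernst--Wild family. The critical mode is a coupled gravitational and electromagnetic wave trapped near a stable light ring.
\end{abstract}

\maketitle

\section{Introduction}

The classification of black holes in equilibrium has two steps. One first shows that stationarity forces a second, rotational, symmetry. One then solves the resulting two-dimensional problem. For asymptotically flat analytic spacetimes the first step goes back to Hawking \cite{Haw}. We refer to \cite{CCH} for a review and to \cite{AIK} for rigidity near Kerr without analyticity.

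This paper concerns the same question for a black hole in an external magnetic field. We show that the first step is false there. We begin with the equations and the known solutions.

\subsection{The Einstein--Maxwell equations in a magnetic universe}
A Lorentzian metric $g$ and a two-form $F$ on a four-manifold solve the Einstein--Maxwell equations if
\begin{equation}\label{EM}
\Ric(g)_{\mu\nu}=T_{\mu\nu}:=2F_{\mu\alpha}F_\nu{}^\alpha-\tfrac12g_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta},
\qquad dF=0,\qquad d{*F}=0 .
\end{equation}
A self-gravitating uniform magnetic field of strength $B$ is described by Melvin's solution \cite{Mel}. With $H=1+B^2\tilde r^2/4$, it is
\[
g_B=H^2(-d\tilde t^2+d\tilde r^2+d\tilde z^2)+H^{-2}\tilde r^2d\tilde\phi^2,
\qquad F_B=BH^{-2}\tilde r\,d\tilde r\wedge d\tilde\phi .
\]

\begin{definition}\label{def}
A \emph{stationary magnetized black hole} of class $C^J$ is a $C^J$ solution of \eqref{EM} on $\R_t\times(0,\infty)_s\times S^2$, invariant under $K=\partial_t$, with the following properties.
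\begin{itemize}
\item[(a)] The level sets of $t$ are Cauchy surfaces.
\item[(b)] In the coordinates $se^{\pm t}$ the solution is $C^J$ up to the boundary, which is a bifurcate Killing horizon of $K$.
\item[(c)] There are $B>0$ and coordinates at infinity in which $g-g_B\to0$ uniformly as $s\to\infty$, in the natural orthonormal frame of $g_B$. In each of the halves $\pm\tilde z\ge0$, the field $F$ converges in the same sense to a constant duality rotation of $F_B$.
\end{itemize}
\end{definition}

The duality rotation in (c) allows the electric flux of a charged hole to escape along the axis.

Ernst \cite{Er} found a static solution of this kind, and Ernst and Wild \cite{EW} magnetized the Kerr--Newman family. Gibbons, Mujtaba and Pope \cite{GMP} showed that the Ernst--Wild solutions are asymptotically Melvin precisely when their charge and angular momentum satisfy a certain relation. Hiscock \cite{His} proved that Ernst's solution is unique among static solutions, but he had to assume axisymmetry. The more recent exact solutions with external fields, such as \cite{ML,OP}, are axisymmetric as well. To our knowledge it has remained open whether every stationary magnetized black hole is axisymmetric, and whether the Ernst--Wild solutions are the only ones.

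\subsection{Black holes with few symmetries}
Symmetry breaking is known when the theory is changed. With a negative cosmological constant there are static black holes with non-symmetric conformal infinity \cite{ACD}, and black holes with a single helical Killing field have been constructed numerically \cite{DHS,DSW}. With a charged massive vector field, Ridgway and Weinberg \cite{RW} found static black holes without rotational symmetry by formal perturbation theory. With a massive complex scalar field there are hairy black holes with axisymmetric metric, found numerically in \cite{HR} and constructed rigorously in \cite{CSR}.

A magnetic universe also confines waves. Brito, Cardoso and Pani \cite{BCP} found numerically a superradiant instability of test scalar fields on magnetized black holes, and stationary test scalar clouds were studied in \cite{SH}. We know of no earlier construction, rigorous or numerical, of a non-axisymmetric stationary magnetized black hole solving \eqref{EM} itself.

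\subsection{Main result and ideas of the proof}
Our trivial solutions $(g_0,F_0)$ are the Ernst--Wild solutions with field parameter $2$, mass parameter $M$, and rotation and charge parameters
\begin{equation}\label{par}
a=4\Omega M^2,\qquad q=-2Ma,\qquad \Omega\in[2,4].
\end{equation}
They are written down in Section \ref{s2}. For small $M$, the number $\Omega$ is approximately the angular velocity of the horizon. We shall see that there is a threshold $\Omega_*=16/(3\sqrt3)+O(M)$ below which the horizon generator is timelike in the whole exterior.

\begin{theorem}\label{main}
There is $M_0>0$ such that for every $M\in(0,M_0)$ and every integer $J\ge4$ there is $m_0$ with the following property. For each integer $m\ge m_0$ and each sufficiently small $\varepsilon>0$ there is a stationary magnetized black hole $(g,F)$ of class $C^J$ such that:
\begin{itemize}
\item[(1)] $K$ is timelike in the whole exterior and is not hypersurface orthogonal;
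\item[(2)] $(g,F)$ is invariant under the rotation by $2\pi/m$, but every Killing field of $g$ is a constant multiple of $K$;
\item[(3)] $(g,F)$ is at distance $O_m(\varepsilon)$, in the norms of Section \ref{s31}, from the trivial solution with parameter
\[
\Omega=\Omega_*-\frac{c(M)}{m}+O(m^{-3/2}),\qquad c(M)>0 .
\]
\end{itemize}
In particular these black holes are neither static nor axisymmetric.
\end{theorem}

\begin{remark}
By scaling, any field strength $B$ can be prescribed, and the smallness condition concerns the product $BM$. The theorem says nothing about asymptotically flat spacetimes, or about uniqueness among static magnetized black holes. The order $J$ is arbitrary, but $m_0$ and the range of $\varepsilon$ depend on it.
\end{remark}

\begin{remark}
It was observed numerically in \cite{GMP} that the ergoregion of the horizon generator shrinks to an equatorial circle and then disappears. Lemma \ref{ring} proves this for small $M$. Our solutions lie on the side of the threshold where there is no ergoregion.
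\end{remark}

We work in the frame that rotates with the horizon and in a class of $m$-fold symmetric fields. The ordering of the critical angular velocities then leaves a single critical mode. This is the scheme used for Kelvin waves of the Euler equations by Burbea \cite{Bur} and by Cao, Fan, Li and Qin \cite{CFLQ}. Two difficulties are specific to \eqref{EM}.

First, the stationary equations are elliptic only if $K$ is timelike. In that case a scalar wave has no decaying $K$-invariant mode, by the maximum principle. Our key observation is that the Einstein--Maxwell system does have one. A wave trapped at a stable light ring has the zero-point energy $\lambda_1+\lambda_2$ of a planar oscillator. The conversion of gravitational into electromagnetic waves in a background field, discovered by Gertsenshtein \cite{Ger}, lowers this energy by an amount $2\mu$. We show that $2\mu>\lambda_1+\lambda_2$, so the mode appears while the problem is still elliptic.

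Second, the wave acts as a source for the axisymmetric part of the field, which decays slowly in a degenerate geometry. We treat this part as a perturbed harmonic map into the complex hyperbolic plane, in the spirit of \cite{Wei,CSR}. An isometry of the target converts the Melvin end into an asymptotically flat one, and the charge and angular momentum carried by the source are compensated at the horizon.

The splitting into a mean field and a wave goes back to Brill and Hartle \cite{BH}. We also use DeWitt's background gauge \cite{DeW}, the treatment of a horizon as an origin of polar coordinates as in \cite{AKW}, and Simon's localization argument \cite{Sim}.

\subsection{Notation and organization}
We fix $\alpha\in(0,1)$. The other constants are chosen in this order: $M$ small, an integer $k\ge6$ large in terms of $J$, an even integer $N$ large, $m$ large, $\varepsilon$ small. From Section \ref{s3} on, implicit constants may depend on $M,k,N$, except in terms written as $O(M^j)$. Dependence on $m$ is shown by a subscript. We write $\cs=\cos\theta$ and $\Sn=\sin^2\theta$.

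Section \ref{s2} describes the reduced equations and the trivial solutions. Section \ref{s3} solves the axisymmetric equations with sources. Section \ref{s4} contains the spectral analysis and the proof of Theorem \ref{main}. The two appendices collect linear estimates.

\section{Preliminary: the reduced equations and trivial solutions}\label{s2}

On the strip $\{s>0,\ 0<\theta<\pi\}$, the symbols $\cdot$, $\Delta$, $\dv$, $\star$ refer to the flat metric, with $\star ds=d\theta$. We put $\dv_W=W^{-1}\dv(W\,\cdot)$. Consider fields
\begin{equation}\label{ans}
\begin{gathered}
\bar g=X^{-1}\mathfrak g+X(d\phi+\varpi dt)^2,\qquad
\mathfrak g=-W^2dt^2+e^{2\nu}(ds^2+d\theta^2),\\
\bar F=d\bar A,\qquad \bar A=\eta\,dt+\chi(d\phi+\varpi dt),
\end{gathered}
\end{equation}
with coefficients depending on $(s,\theta)$. Define
\[
\omega=\frac{X^2}{W}\star d\varpi,\qquad e=\frac XW\star(d\eta+\chi\,d\varpi),\qquad v=\frac{X\varpi}{W},
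\]
\[
\mathcal Q=\frac{dX^2+\omega^2}{X^2}+4\,\frac{d\chi^2+e^2}{X},\qquad
\mathcal R=\Ric(\mathfrak g)-\tfrac12\mathcal Q .
\]
Then $\bar F=d\chi\wedge(d\phi+\varpi dt)-WX^{-1}{\star e}\wedge dt$ and
\begin{equation}\label{speed}
\bar g(K,K)=-W^2X^{-1}(1-v^2),\qquad X\,\bar g^{-1}(d\phi,d\phi)=1-v^2 .
\end{equation}

We recall the standard reduction along $\partial_\phi$ of the Lagrangian $\mathcal L=(\mathrm{Scal}_g-F_{\alpha\beta}F^{\alpha\beta})\,dv_g$; see \cite{CCH,GMP}. Up to nonzero factors, the Euler--Lagrange expression for the three-metric is $\mathcal R-\frac12(\tr\mathcal R)\mathfrak g$, and those for $X,\chi,\eta,\varpi$ are $E_2,\dots,E_5$ in the following list:
\begin{equation}\label{E}
\begin{aligned}
E_1&=-e^{2\nu}\mathcal R^t_t=W^{-1}\Delta W,\\
E_2&=\dv_Wd\log X+X^{-2}|\omega|^2+2X^{-1}(|d\chi|^2+|e|^2),\\
E_3&=\dv_W(X^{-1}d\chi)+X^{-2}\omega\cdot e,\\
E_4&=\star de,\qquad E_5=\star d(\omega+4\chi e),\\
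E_6&=\mathcal R_{ss}-e^{2\nu}\mathcal R^t_t
=-\Delta\nu+W^{-1}(W_{\theta\theta}+\nu_sW_s-\nu_\theta W_\theta)-\tfrac12\mathcal Q_{ss}.
\end{aligned}
\end{equation}
Thus \eqref{EM} is equivalent to $E_1=\dots=E_6=\mathcal R_{\theta\theta}=\mathcal R_{s\theta}=0$. Given one-forms $\omega,e$ come from functions $\varpi,\eta$ exactly when
\begin{equation}\label{int}
\dv_W(X^{-2}\omega)=0,\qquad \dv_W(X^{-1}e)=X^{-2}\omega\cdot d\chi .
\end{equation}
The conditions for a horizon with surface gravity one, and for a regular axis, are
\begin{equation}\label{reg}
\varpi=0,\quad e^\nu=W_s\quad\text{at }s=0;\qquad\qquad
e^\nu X^{-1}\sin\theta=1\quad\text{at }\theta=0,\pi .
\end{equation}

For a map $\Phi=(X,Y,\zeta)$ with $\zeta=\chi+i\psi$, put $\omega_\Phi=dY-2\im(\bar\zeta d\zeta)$. If $\omega=\omega_\Phi$ and $e=d\psi$, then $E_4=E_5=0$ and $\mathcal Q$ is the pull-back of the metric of the complex hyperbolic plane. The equations $E_2=E_3=0$ and \eqref{int} then express the vanishing of
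\begin{equation}\label{tension}
\begin{gathered}
\mathcal T_1=\dv_Wd\log X+\frac{|\omega_\Phi|^2}{X^2}+\frac{2|d\zeta|^2}{X},\\
\mathcal T_2=\dv_W\frac{d\zeta}X-i\,\frac{\omega_\Phi\cdot d\zeta}{X^2},\qquad
\mathcal T_3=\dv_W\frac{\omega_\Phi}{X^2}.
\end{gathered}
\end{equation}
Here $(\mathcal T_1,2\sqrt X\mathcal T_2,X\mathcal T_3)$ are the orthonormal components of the tension field of $\Phi$ with weight $W$.

Let $\mathcal Z=X+|\zeta|^2+iY$. The Harrison transformation $\hat\Phi\mapsto\Phi$ is defined by
\[
\mathcal Z=\hat{\mathcal Z}/\Lambda,\qquad \zeta=1-(1+\hat\zeta)/\Lambda,\qquad
\Lambda=1+2\hat\zeta+\hat{\mathcal Z}.
\]
It is holomorphic and gives $X=\hat X/|\Lambda|^2$. Since $-\log X$ is a K\"ahler potential, it is an isometry. Since $2\partial\log X=(dX+i\omega_\Phi)/X$, we also have
\begin{equation}\label{twist}
\omega_\Phi/X=\omega_{\hat\Phi}/\hat X-2\,d\arg\Lambda .
\end{equation}

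We now describe the trivial solutions. Put
\[
\varkappa=\sqrt{M^2-a^2-q^2},\quad R=M+\varkappa\cosh s,\quad R_+=M+\varkappa,\quad (r,z)=(R\sin\theta,R\cos\theta).
\]
The potentials of the Kerr--Newman solution are \cite{EW}
\[
\hat\zeta_0=-iq\cs+\frac{qa\Sn}{R+ia\cs},\qquad
\hat{\mathcal Z}_0=(R^2+a^2)\Sn+q^2\cs^2-2iMa\cs(3-\cs^2)+2a\Sn\frac{Ma\Sn+iq^2\cs}{R+ia\cs}.
\]
Let $\Phi_0$ be the Harrison transform of $\hat\Phi_0$. Because $q=-2Ma$,
\begin{equation}\label{Lam}
\Lambda_0=1+q^2+\Sn\Big(R^2+a^2-q^2+iq\cs+2a\,\frac{q+Ma\Sn+iq^2\cs}{R+ia\cs}\Big).
\end{equation}
The three-metric is that of Kerr--Newman, with constant factors chosen so that \eqref{reg} holds:
\[
W_0=\frac{R_+^2+a^2}{(1+q^2)^2}\sinh s\sin\theta,\qquad
e^{2\nu_0}=\frac{(R^2+a^2)^2-a^2\varkappa^2\Sn\sinh^2s}{(1+q^2)^4}\,\Sn .
\]
Together with $\varpi_0|_{s=0}=0$, this defines $(g_0,F_0)$. Below, $v_0$ is its function $v$, and
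\[
\ell(r)=\frac r{(1+r^2)^2},\qquad \ell_*=\max\ell=\ell(3^{-1/2})=\frac{3\sqrt3}{16},\qquad
\delta(\Omega)=\inf(1-v_0^2).
\]

\begin{lemma}\label{ring}
Let $M$ be small. The infimum $\delta(\Omega)$ is attained at a single point, which lies on $\theta=\pi/2$ and is a nondegenerate minimum. Outside any neighbourhood of this point the infimum is strictly larger. The function $\delta$ is smooth, $\delta'<0$, and $\delta(\Omega_*)=0$ for some $\Omega_*=\ell_*^{-1}+O(M)$.

Let $x_*=(s_*,\pi/2)$ be the minimum point for $\Omega=\Omega_*$. Let $x_1,x_2$ be the multiples of $s-s_*$ and $\theta-\pi/2$ that are orthonormal for $g_0/X_0$ at $x_*$. Define $\lambda_1,\lambda_2,\mu>0$ by
\[
1-v_0^2=\lambda_1^2x_1^2+\lambda_2^2x_2^2+O(|x|^3),\qquad
\mu=X_0\,\big|i_{\nabla\phi}F_0\big|_{g_0}(x_*).
\]
Then
\begin{equation}\label{Gamma}
\Gamma:=2\mu-\lambda_1-\lambda_2>0 .
\end{equation}
\end{lemma}

\begin{proof}
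The function $v$ is unchanged when $t$ is rescaled, so we may compute with $W=\varkappa\sinh s\sin\theta$. We have $a=O(M^2)$, $q=O(M^3)$ and $R\ge R_+=2M(1+O(M^2))$. The explicit formulas give, uniformly,
\begin{gather*}
\hat X_0=r^2(1+O(M^2)),\qquad \Lambda_0=1+r^2+O(M^3),\\
\omega_{\hat\Phi_0}(\partial_{\cs})=-6Ma\Sn(1+O(M^2)),\qquad
|\Lambda_0|^2\partial_{\cs}\arg\Lambda_0=O(M^3)(1+r^2).
\end{gather*}
Since $\partial_R\varpi=-\Sn X^{-2}\omega(\partial_\cs)$, formula \eqref{twist} yields
\[
\partial_R\varpi=6MaR^{-4}(1+O(M^2))+O(M^3)(R^{-2}+\Sn).
\]
Integrating from $R_+$, we get $\varpi=\Omega(1-R_+^3/R^3)+(1-R_+/R)\,O(M^2+M^3r)$. Moreover $X_0/W=\ell(r)(1-R_+/R)^{-1/2}(1+O(M^2))$. Hence, uniformly on the strip,
\begin{equation}\label{v0}
v_0=\Omega\,\ell(r)\,\frac{1-R_+^3/R^3}{\sqrt{1-R_+/R}}+O(M^2).
\end{equation}
On compact subsets of $\{r>0\}$ the same computation bounds all derivatives of the error in $(r,z,\Omega)$ by $O(M^2)$.

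The fraction in \eqref{v0} is bounded, so $v_0$ is small for $r\le r_1$ if $r_1$ is small. For $r\ge r_1$ we have $v_0=\Omega\ell(r)(1+M/R)+O(M^2)$. Fix a small disc around $(3^{-1/2},0)$. The supremum of $|v_0|$ outside the disc is smaller than the value at its centre by at least a fixed multiple of $M$. Inside the disc, $\partial_r^2v_0\le-c$, $\partial_z^2v_0\le-cM$ and $\partial_r\partial_zv_0=O(M)$, so the Hessian is negative definite. Thus the maximum is unique and nondegenerate, and it lies on $z=0$ by symmetry. Its value is $\Omega\ell_*+O(M)$ and its $\Omega$-derivative is $\ell_*+O(M)$. This proves the first part.

Let $M\to0$. Near $x_*$ the $(r,z)$ part of $g_0/X_0$ tends to $\ell^{-2}(dr^2+dz^2)$, and $v_0\to\ell/\ell_*$. Since $(\log\ell)''=-9/2$ at $r=3^{-1/2}$, we obtain $\lambda_1\to3\ell_*/\sqrt2$ and $\lambda_2\to0$. Next, $X\,i_{\nabla\phi}\bar F=-d\chi+v{\star e}$ and $\zeta_0\to r^2/(1+r^2)$. Hence $\mu\to2r(1+r^2)^{-3}=\frac32\ell_*$. Therefore $\Gamma\to3\ell_*(1-2^{-1/2})>0$.
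\end{proof}

\section{Axisymmetric fields with prescribed sources}\label{s3}

\subsection{Function spaces}\label{s31}
We use the coframe
\[
\vartheta^0=\frac{W_0}{X_0}dt,\qquad \vartheta^1=\frac{e^{\nu_0}}{X_0}ds,\qquad
\vartheta^2=\frac{e^{\nu_0}}{X_0}d\theta,\qquad \vartheta^3=d\phi,
\]
in which $g_0/X_0=-(\vartheta^0)^2+(\vartheta^1)^2+(\vartheta^2)^2+(\vartheta^3+v_0\vartheta^0)^2$. All tensors are independent of $t$. Tensors belonging to different values of $\Omega$ are identified through their components.

Regard $(s,\tau)$ as polar coordinates on $\R^2$, and equip $\mathcal N=\R^2\times(0,\pi)\times S^1_\phi$ with the product metric
\[
\G=X_0^{-2}\big(W_0^2d\tau^2+e^{2\nu_0}(ds^2+d\theta^2)\big)+d\phi^2 .
\]
By \eqref{reg} it is smooth across $s=0$. We have
\[
W_0/X_0\simeq\tanh s/\ell(r),\qquad e^{\nu_0}/X_0\simeq(1+r^2)^2/\sin\theta .
\]
The functions $\log X_0$, $\nu_0$ and $\log(W_0/\tanh s)$ have bounded derivatives of all positive orders with respect to $\sin\theta\,\partial_s$ and $\sin\theta\,\partial_\theta$. Hence $\G$ is complete and has bounded geometry. The weight
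\[
\rho=\sin\theta/\cosh s
\]
has bounded logarithmic derivatives. Unit balls of $\G$ have size at least $c\rho^4$ in $(s,\theta)$.

The substitution $dt=-i\,d\tau$ turns a $t$-independent tensor into a complex $\tau$-invariant tensor on $\mathcal N$. It commutes with all natural tensor operations. We denote by $C^k_\G$ the space of real $t$-independent tensors whose image lies in $C^{k,\alpha}(\mathcal N,\G)$. By Lemma \ref{polar}, regularity at $s=0$ has the following meaning for one-forms and two-tensors. Components with exactly one index $0$ are odd in $s$, the others are even, and the sum of the $00$ and $11$ components vanishes at $s=0$.

Let $\HH^k$ be the space of functions in $C^{k,\alpha}(\R^2_{s,\theta})$ that are even about $s=0$, $\theta=0$ and $\theta=\pi$. Put $\HH^k_*=(\cosh s)^{-1/2}\HH^k$. A ring, as in $\mathring\HH^k$, denotes the subspace of functions vanishing at $s=0$. The space $\HH^k_{\rm odd}$ is defined like $\HH^k$, with functions odd in $s$. The space of sources $\mathbb Y$ consists of the $\mathsf f=(f_1,\dots,f_6)$, invariant under $\theta\mapsto\pi-\theta$, with
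\[
f_1,f_2,f_3\in\rho^N\HH^{k-2},\qquad f_4,f_5\in\rho^N\HH^{k-2}_{\rm odd},\qquad f_6\in\rho^N\mathring\HH^{k-2}.
\]
We call a map between Banach spaces \emph{regular} if it is smooth and, together with its derivatives, depends continuously on $\Omega$. Finally,
\[
L_{p,d}=\partial_s^2+p\coth s\,\partial_s+\partial_\theta^2+d\cot\theta\,\partial_\theta .
\]
For integers $p,d\ge1$ this is the Laplacian of $\mathbb H^{p+1}\times S^{d+1}$ on rotation invariant functions.

\subsection{Solution of six equations}

\begin{proposition}\label{axi}
For small $\mathsf f\in\mathbb Y$ there is a pair $(\bar g,\bar F)$ of the form \eqref{ans}, invariant under $\theta\mapsto\pi-\theta$, with $E_j=f_j$ for $j=1,\dots,6$. It satisfies the horizon conditions in \eqref{reg}, and it satisfies the axis condition at $s=0$. It equals $(g_0,F_0)$ for $\mathsf f=0$, and
\[
\mathsf f\longmapsto(\bar g/X_0,\ \bar F/\sqrt{X_0})\in C^k_\G\times C^{k-1}_\G
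\]
is regular.
\end{proposition}

\begin{proof}
\emph{Step 1: the equations $E_1,E_4,E_5$.}
Write $W=W_0e^{w+\bar w}$, where $w\in\HH^k_*$ and $\bar w$ is a constant to be fixed in Step 4. The equation $E_1=f_1$ reads $L_{2,2}(e^w-1)=f_1e^w$. Lemma \ref{lin}(1) gives a small solution.

By Lemma \ref{lin}(3) there are one-forms $\beta_j=\rho^N{\star d\varphi_j}$ with $\star d\beta_j=f_j$, for $j=4,5$. Their $s$-components are odd in $s$ and their $\theta$-components are even in $s$. We set
\[
e=d\psi+\beta_4,\qquad \omega=\omega_\Phi+\beta_5-4\chi\beta_4 .
\]
Then $\omega+4\chi e=d(Y+2\chi\psi)+\beta_5$. So $E_4=f_4$ and $E_5=f_5$ for every $\Phi$.

\emph{Step 2: the map $\Phi$.}
We take $\Phi$ to be the Harrison transform of
\[
\hat X=\hat X_0e^{y_1},\qquad \hat\zeta=\hat\zeta_0+R\Sn y_2,\qquad
\hat Y=\hat Y_0+R^2\Sn^2y_3+2R\Sn\im\big(\overline{\hat\zeta_0}\,y_2\big),
\]
where $y=(y_1,y_2,y_3)$ has entries in $\HH^k_*$ and $y_2$ is complex. Then
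\[
\omega_{\hat\Phi}=\omega_{\hat\Phi_0}+d(R^2\Sn^2y_3)-4R\Sn\im(\bar y_2d\hat\zeta_0)-2R^2\Sn^2\im(\bar y_2dy_2).
\]
The $s$- and $\theta$-components of $d\hat\zeta$ carry the factors $R\sin^2\theta$ and $R\sin\theta$. Those of $\omega_{\hat\Phi}$ carry $R^2\sin^4\theta$ and $R^2\sin^3\theta$. In \eqref{tension} these factors cancel the powers of $\hat X\simeq R^2\Sn$. Consequently $(\mathcal T_1,R\mathcal T_2,R^2\mathcal T_3)(\hat\Phi)$ is a smooth function, with coefficients bounded in every $C^j$, of the following quantities: $y$, $w$, their derivatives up to order two, and the results of applying $(\sin\theta)^{-1}\partial_\theta$ and $\coth s\,\partial_s$ to $y$ and $w$. It vanishes for $y=w=0$. So it defines a regular map from $\HH^k_*$ to $\HH^{k-2}_*$.

The equations $E_2=f_2$, $E_3=f_3$ and \eqref{int} equate the tension field of $\Phi$, and hence that of $\hat\Phi$, to a finite sum. Each term has a factor $f_2$, $f_3$, $\beta_j$ or $\dv_W\beta_j$. The other factors grow, with their derivatives, at most like a power of $\rho^{-1}$ that does not depend on $N$. For large $N$ this sum is therefore a regular map into $\HH_*^{k-2}$, and it vanishes for $\mathsf f=0$. By the implicit function theorem it remains to invert the linearization $\mathcal J$ in $y$ at zero.

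\emph{Step 3: invertibility of $\mathcal J$.}
The diagonal entries of $\mathcal J$ are positive multiples of $L_{1,1}$, $L_{1,3}$, $L_{1,5}$. Row $j$ may also contain $(\sin\theta)^{-1}\partial_\theta y_i$, but only for $i<j$. All other terms have order at most one and bounded coefficients. Hence the Schauder estimates can be applied row by row, and the Dirichlet problem on $\{|s|\le s_1\}$ has index zero.

The vector field $\mathbf y$ along $\hat\Phi_0$ defined by $y$ satisfies
\[
|\mathbf y|^2\simeq y_1^2+\Sn|y_2|^2+\Sn^2y_3^2 .
\]
The Jacobi operator of the harmonic map $\hat\Phi_0$, applied to $\mathbf y$, has length at most $C|\mathcal Jy|$. The target has negative curvature, so Kato's inequality gives
\[
L_{1,1}|\mathbf y|\ge-C|\mathcal Jy|
\]
weakly on $\mathbb H^2\times S^2$. The axis causes no difficulty, since it has codimension two and $|\mathbf y|$ is Lipschitz. We compare with the supersolution \eqref{bar}. This gives $|\mathbf y|\lesssim(\cosh s)^{-1/2}\|\mathcal Jy\|_{\HH^{k-2}_*}$, both for $y\in\HH^k_*$ and for the Dirichlet problems. In particular the Dirichlet problems are solvable. By interpolation, the lower order term in the local Schauder estimate can be taken to be $\sup|\Sn y|$, which we have just bounded. Letting $s_1\to\infty$, we conclude that $\mathcal J:\HH^k_*\to\HH^{k-2}_*$ is an isomorphism.

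\emph{Step 4: the equation $E_6$.}
Put $\nu=\nu_0+\bar w+w+\gamma$ with $\gamma\in\mathring\HH^k$, so that $e^\nu=W_s$ at $s=0$. The function $n_0=\nu_0-\log\sin\theta$ is smooth and even, has bounded derivatives, and is constant on $s=0$. Subtracting the equation for the trivial solution, we see that $E_6=f_6$ is equivalent to
\begin{multline}\label{gam}
L_{-1,1}\gamma=-(w_{ss}-\coth s\,w_s)+w_s(n_0+w+\gamma)_s-w_\theta(n_0+\gamma)_\theta\\
-\tfrac12(\mathcal Q_{ss}-\mathcal Q_{0,ss})-f_6 .
\end{multline}
Each of the five terms on the right lies in $\mathring\HH^{k-2}_*$. For the fourth, note that $\mathcal Q_{ss}$ is a sum of squares of functions odd in $s$, and that up to terms containing $\beta_j$ it can be computed from $\hat\Phi$. Lemma \ref{lin}(2) and a Neumann series solve \eqref{gam}.

On the axis $\Lambda=1+q^2$, so the axis condition reads
\begin{equation}\label{axis}
\bar w+w+\gamma=y_1\qquad(\theta=0,\pi).
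\end{equation}
We choose $\bar w$ so that this holds at $(s,\theta)=(0,0)$. All steps respect the reflection $\theta\mapsto\pi-\theta$, under which $\psi$ and $Y$ are odd. So it holds at $(0,\pi)$ too.

\emph{Step 5: the function $\varpi$ and the final bounds.}
Let $C^k_e$ be the $C^{k,\alpha}$ space of the hyperbolic metric $(ds^2+d\theta^2)/\Sn$ on $\R\times(0,\pi)$. For components with the right behaviour at $s=0$, its norm controls that of $C^k_\G$. We have
\[
\re\Lambda=\hat X+|1+\hat\zeta|^2,\qquad
\im\Lambda=\im\Lambda_0+r^2\Sn y_3+2r\sin\theta\,\im\big((1+\overline{\hat\zeta_0})y_2\big).
\]
Together with \eqref{Lam}, this shows that
\[
|\Lambda|\simeq1+r^2,\qquad \Lambda-1-q^2\in r^2C^k_e,\qquad \arg\Lambda\in\sin\theta\,(\cosh s)^{-1/2}C^k_e .
\]
By \eqref{twist} and the formula for $\zeta$, we obtain for the coordinate components
\begin{equation}\label{edge}
(X/X_0)^{\pm1}\in C^k_e,\qquad
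\frac\omega X\in(\cosh s)^{-1/2}C^{k-1}_e,\qquad
\frac{\sin\theta}{\sqrt X}\,(d\chi,e)\in C^{k-1}_e ,
\end{equation}
with regular dependence on $\mathsf f$.

By \eqref{int} the form $-WX^{-2}{\star\omega}$ is closed, and it vanishes at $s=0$. Let $\varpi$ be its primitive that vanishes there. For $R\le2$, integration in $s$ gives $|v|\lesssim s$. For $R\ge1$, \eqref{edge} gives $|\nabla_{r,z}\varpi|\lesssim\ell(r)^{-1}R^{-3/2}$. We integrate first along $r=1$ and then at fixed $z$. This gives a constant $\varpi_\infty$ with
\begin{equation}\label{varpi}
|\varpi-\varpi_\infty|\lesssim(1+|z|)^{-1/2}+(r^4+|\log r|)R^{-3/2}\qquad(R\ge2).
\end{equation}
Hence $v\simeq\ell(r)\varpi$ is bounded there as well.

Near $s=0$, the identity $s^{-2}\varpi=\int_0^1\sigma\,(s^{-1}\varpi_s)(\sigma s,\theta)\,d\sigma$ shows that $v/s\in C^{k-1}_e$. Now
\[
dv=-X^{-1}{\star\omega}+v\,d\log(X/W)
\]
gives $v\in C^k_e$, and $v$ is odd in $s$. Taking the primitive is a bounded linear operation in these norms, so $v$ depends regularly on $\mathsf f$. Together with \eqref{edge} and $\gamma|_{s=0}=0$, this proves the proposition.
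\end{proof}

\subsection{The two remaining equations}

\begin{lemma}\label{bianchi}
Let $(\bar g,\bar F)$ be as in Proposition \ref{axi}. Let $\mathcal R'$ be a symmetric tensor whose only nonzero components are $\mathcal R'_{\theta\theta}$ and $\mathcal R'_{s\theta}$, and let these be $C^2$ functions on the open strip. Assume that $\mathcal R'-\frac12(\tr\mathcal R')\mathfrak g$ is divergence free for $\mathfrak g$, and that the $(s,\theta)$ components of $\mathcal R'-\mathcal R$ are bounded. Then $\mathcal R'=0$, the conditions \eqref{reg} hold everywhere, and $(\bar g,\bar F)$ satisfies Definition \ref{def}(c).
\end{lemma}

\begin{proof}
Put $\Psi=\mathcal R'_{\theta\theta}$. It differs by a bounded function from
\[
\mathcal R_{\theta\theta}-\mathcal R_{ss}
=W^{-1}(W_{ss}-W_{\theta\theta}-2\nu_sW_s+2\nu_\theta W_\theta)-\tfrac12(\mathcal Q_{\theta\theta}-\mathcal Q_{ss}).
\]
The only unbounded terms here are $2\nu_\theta W_\theta/W$ and $\frac12(\partial_\theta\log\hat X)^2$. Both equal $2\cot^2\theta+O(1)$, and they cancel. So $\Psi$ is bounded.

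The divergence condition reads
\[
2(W\mathcal R'_{s\theta})_\theta=W\Psi_s,\qquad
2(W\mathcal R'_{s\theta})_s=-W\Psi_\theta-2W_\theta\Psi .
\]
It implies
\[
\Delta\Psi+\frac{W_s}W\Psi_s+3\frac{W_\theta}W\Psi_\theta+2\frac{W_{\theta\theta}}W\Psi=0 .
\]
For small $\mathsf f$ we have $W_{\theta\theta}/W\le-\frac12$. The operator on the left maps $-\log(\rho\tanh s)$ to a function that is bounded above. Hence $C-\log(\rho\tanh s)$ is a positive supersolution for large $C$. It tends to $+\infty$ at the boundary and at infinity, so the maximum principle gives $\Psi=0$. Then $W\mathcal R'_{s\theta}$ is constant. It vanishes at $s=0$, so $\mathcal R'=0$.

As $\theta\to0$, the function $\sin\theta\,\mathcal R_{s\theta}$ tends to $\partial_s(\nu-\log X)$. This limit is now zero, so \eqref{axis} propagates along the axis.

By \eqref{gam}, every limit of translates of $\gamma$ as $s\to\infty$ is a bounded solution of $\gamma_{ss}-\gamma_s+\Delta_{S^2}\gamma=0$ on $\R\times S^2$. Expansion in spherical harmonics shows that it is constant, and by \eqref{axis} the constant is $-\bar w$. Therefore, uniformly as $s\to\infty$,
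\[
\nu-\nu_0\to0,\qquad W/W_0\to e^{\bar w},\qquad \hat X/r^2\to1,\qquad \Lambda/(1+q^2+r^2)\to1 .
\]
Also $\ell(r)(\varpi-\varpi_\infty)\to0$ by \eqref{varpi}. This gives $\bar g-g_B\to0$ with
\[
B=2\sqrt{1+q^2},\qquad (\tilde r,\tilde z)=\frac{(r,z)}{1+q^2},\qquad \tilde\phi=\phi+\varpi_\infty t,
\]
and $\tilde t$ a constant multiple of $t$. The orthonormal components of $\bar F$ tend to zero as $r\to\infty$, uniformly in $z$. For bounded $r$ and $z\to\pm\infty$, the form $r^{-1}d\zeta$ tends to $2(1\mp iq)(1+q^2+r^2)^{-2}dr$. This is the duality rotation of $F_B$ by the angle $\mp\arctan q$.
\end{proof}

\section{Non-axisymmetric stationary solutions}\label{s4}

\subsection{The equations for the mean field and the wave}
We look for solutions
\[
g=\bar g+h,\qquad F=\bar F+db,
\]
where $(\bar g,\bar F)$ is given by Proposition \ref{axi} and $(h,b)$ has mean zero in $\phi$. We impose invariance under $\phi\mapsto\phi+2\pi/m$, under $\theta\mapsto\pi-\theta$, and under
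\[
\iota:\ (t,\phi)\mapsto(-t,-\phi)\ \text{ combined with }\ F\mapsto-F,\ b\mapsto-b .
\]
Let $\mathbb X^k_m\subset\rho^NC^k_\G$ be the space of pairs $u=(h/X_0,\ b/\sqrt{X_0})$ with mean zero and these symmetries. Put
\[
V=\dv_{\bar g}h-\tfrac12d\tr_{\bar g}h,\qquad V'=\dv_{\bar g}b,
\]
and consider the action
\begin{equation}\label{act}
I=\int\mathcal L(\bar g+h,\bar A+b)-\int\Big(\tfrac12\bar g^{-1}(V,V)+2V'^2\Big)dv_{\bar g}.
\end{equation}
The integrals are over $(s,\theta,\phi)$. We only use their variations with compact support in the open strip.

Take the Euler--Lagrange expression of $I$ with respect to $(h,b)$, divide it by $dv_{\bar g}$, lower the indices with $\bar g$, and remove the mean. Reverse the trace of the first entry, and multiply the two entries by $-2$ and $-\frac14\sqrt{X_0}$. We call the result $\mathcal F(\Omega,\mathsf f,u)$.

The Euler--Lagrange expression of $I$ with respect to axisymmetric $(\bar g,\bar A)$ is that of $\mathcal L(\bar g,\bar A)$ plus a remainder. By the symmetry $\iota$ it has only the eight components listed in Section \ref{s2}. Its six combinations corresponding to \eqref{E} have the form $\mathsf f+\mathcal S(\Omega,\mathsf f,u)$. We shall solve
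\begin{equation}\label{sys}
\mathcal F(\Omega,\mathsf f,u)=0,\qquad \mathsf f+\mathcal S(\Omega,\mathsf f,u)=0 .
\end{equation}

\subsection{Regularity of the functionals}

\begin{lemma}\label{smooth}
The maps $\mathcal F:\mathbb Y\times\mathbb X^k_m\to\mathbb X^{k-2}_m$ and $\mathcal S:\mathbb Y\times\mathbb X^k_m\to\mathbb Y$ are regular near the origin. Moreover $\mathcal F(\Omega,\mathsf f,0)=0$ and $\|\mathcal S\|\lesssim\|u\|^2$.
\end{lemma}

\begin{proof}
The action is homogeneous under $(g,A)\mapsto(c^2g,cA)$. Hence, before the mean is removed, $\mathcal F$ is a universal analytic function of the following: the two-jets of $\bar g/X_0$ and $u$, the one-jet of $\bar F/\sqrt{X_0}$, and derivatives of $\log X_0$. The part independent of $u$ is axisymmetric, so it is removed with the mean. The claims about $\mathcal F$ follow from Proposition \ref{axi} and the algebra property of H\"older spaces.

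The remainder that defines $\mathcal S$ is the mean of an expression of the same type which vanishes for $u=0$. The terms linear in $u$ have mean zero. So the remainder is quadratic in $u$ and lies in $\rho^{2N}C^{k-2}_\G$ after normalization. Passing to the combinations \eqref{E} and to flat H\"older norms costs a power of $\rho$ that depends only on $k$. This is harmless for large $N$.

It remains to check the behaviour at $s=0$. In the orthonormal frame of \eqref{ans}, $E_4$ and $E_5$ are combinations of components with exactly one index $0$, so $\mathcal S_4,\mathcal S_5$ are odd. The other entries are even. Finally $E_6$ is a multiple of the sum of the $00$ and $11$ components, so $\mathcal S_6$ vanishes at $s=0$.
\end{proof}

\subsection{The linearized operator and spectral analysis}
Let $P=d_u\mathcal F(\Omega,0,0)$. Up to a divergence and terms without derivatives, the quadratic part of the Lagrangian in \eqref{act} is
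\begin{equation}\label{quad}
-\tfrac14\nabla h\cdot\nabla\big(h-\tfrac12(\tr h)g_0\big)-2\nabla b\cdot\nabla b+h\cdot T'(db).
\end{equation}
Here the dots denote contraction with $g_0$, and $T'$ is the derivative of $T$ with respect to $F$ at $F_0$. Let $D$ be the covariant derivative of $\G$ in the directions orthogonal to $\partial_\phi$. By \eqref{speed},
\begin{equation}\label{P}
P=D^*D-(1-v_0^2)\partial_\phi^2+\mathcal B\,\partial_\phi+\mathcal C_1D+\mathcal C_0 .
\end{equation}
The coefficients are independent of $\phi$ and bounded with all derivatives. The mixed term in $\partial_\tau$ and $\partial_\phi$ is included in $\mathcal B$. Indeed $D_{\partial_\tau}$ is algebraic on invariant tensors, and $v_0X_0/W_0$ is smooth at $s=0$. The operator $P$ is uniformly elliptic when $\delta(\Omega)>0$.

\begin{lemma}\label{mix}
Let $\mathcal B_*$ be the $14\times14$ matrix $\mathcal B(x_*)$ for $\Omega=\Omega_*$. Its eigenvalues are $0$, with multiplicity ten, and $\pm2i\mu$, each with multiplicity two. Each of $\pm2i\mu$ has one even and one odd eigenvector under $\theta\mapsto\pi-\theta$. The $(s,\theta)$ block of the $h$-part of these eigenvectors is nonzero.
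\end{lemma}

\begin{proof}
At $x_*$ the covector $p=d\phi$ is null and $p^\sharp$ is a multiple of $K$. Let $p'$ be the null combination of $dt$ and $d\phi$ with $p\cdot p'=1$. Give $p$ the weight $1$, $p'$ the weight $-1$, and $ds,d\theta$ the weight $0$. Extend weights additively to tensors. The metric has weight $0$, so contractions preserve weights.

The wave operators contribute to $\mathcal B_*$ the action of $-2X_0\nabla_{p^\sharp}$ on invariant tensors. This is a multiple of the algebraic action of $\nabla K$. At $x_*$ we have $dg_{tt}=0$, so $dK^\flat=dg_{t\phi}\wedge p$ has weight $1$. Thus this contribution raises weights.

The coupling terms are contractions with $p\otimes F_0$. We have $F_0=p'\wedge\mathsf E+{}$(terms of higher weight), where $\mathsf E=i_{p^\sharp}F_0$ lies in the span of $ds,d\theta$. Hence $\mathcal B_*$ is triangular with respect to the weights, and its diagonal part is obtained by replacing $F_0$ with $p'\wedge\mathsf E$. Let $\mathcal Mb=T'(p\wedge b)$ after this replacement. By \eqref{quad}, the diagonal part is
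\[
(h,b)\longmapsto X_0\big(-2\mathcal Mb,\ \tfrac14\mathcal M^{\sf T}h\big),
\]
where the transpose is taken with respect to $g_0$.

Let $\pi_\perp$ be the $(s,\theta)$ block of $g_0$. For $b$ in the span of $ds,d\theta$ we compute
\[
\mathcal Mb=2\big(\mathsf E\otimes b+b\otimes\mathsf E-(\mathsf E\cdot b)\pi_\perp\big),\qquad
\mathcal Mb\cdot\mathcal Mb=8|\mathsf E|^2|b|^2 .
\]
Moreover $\mathcal Mp=0$, and $\mathcal Mp'$ has weight $-1$, so it is orthogonal to the range of $\mathcal M$. Therefore $\mathcal M^{\sf T}\mathcal M=8|\mathsf E|^2\pi_\perp$. The square of the diagonal part acts on $b$ as $-4X_0^2|\mathsf E|^2\pi_\perp=-4\mu^2\pi_\perp$. This gives the eigenvalues, and the choices $b=ds$ and $b=d\theta$ give the two parities.

Finally, the component of lowest weight of an eigenvector of $\mathcal B_*$ is an eigenvector of the diagonal part. For the eigenvalues $\pm2i\mu$, its $h$-part is a nonzero multiple of $\mathcal Mb$.
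\end{proof}

Put $d=\frac14\min\{\Gamma,\lambda_1,\lambda_2,\mu\}$ and
\[
I_m=\{\Omega:\ |m\delta(\Omega)-\Gamma|\le d\}.
\]
By Lemma \ref{ring}, this is a compact interval on which $\delta>0$ and $|\Omega-\Omega_*|\lesssim1/m$. This is where \eqref{Gamma} is used.

By the real Jordan form, there is an inner product on the fibre at $x_*$ in which the semisimple part of $\mathcal B_*$ is skew and the nilpotent part has norm at most $d$. The reflection in $\theta$ commutes with $\mathcal B_*$ and $\iota$ anticommutes with it. So we may average, and assume that both are isometries. We extend this product to a symmetric, $\phi$-independent fibre metric which equals that of $\G$ outside a small neighbourhood of $x_*$. This changes only $\mathcal C_0$ and $\mathcal C_1$ in \eqref{P}. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the resulting $L^2(\mathcal N)$ product and norm.

Let $\mathbf w$ be the even eigenvector with $i\mathcal B_*\mathbf w=-2\mu\mathbf w$. Let $\kappa\ge0$ be a fixed symmetric cut-off function, equal to one near $x_*$. Define
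\[
u_*=c_m\re\Big(\kappa(x)\,e^{-m(\lambda_1x_1^2+\lambda_2x_2^2)/2}\,e^{im\phi}\,\mathbf w\Big),\qquad\|u_*\|=1 .
\]
The eigenvalue is simple among even vectors. So the phase of $\mathbf w$ can be chosen to make $u_*$ invariant under $\iota$, and then $u_*\in\mathbb X^k_m$.

\begin{proposition}\label{spec}
For large $m$ and all $\Omega\in I_m$, the map
\[
(\mathbb X^k_m\cap u_*^\perp)\times\R\to\mathbb X^{k-2}_m,\qquad(u',\sigma)\mapsto Pu'-\sigma u_*
\]
is an isomorphism. The solution of $P(u_*+u_1)=\sigma_1u_*$, $u_1\perp u_*$, satisfies
\[
\|u_1\|\lesssim m^{-1/2},\qquad \sigma_1=m\big(m\delta(\Omega)-\Gamma\big)+O(m^{1/2}).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: coercivity.}
Write $u=\sum u_ne^{in\phi}$. The form $\langle Pu,u\rangle$ is a sum over the modes, and it suffices to consider $n=m,2m,\dots$ Let $U=1-v_0^2-\delta$, and let $\mathcal A$ be the Hermitian part of $i\mathcal B$. The contribution $Q_n$ of the mode $n$ satisfies
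\begin{equation}\label{Gar}
Q_n\ge(1-n^{-1/2})\|Du_n\|^2+\big\langle(n^2\delta+n^2U+n\mathcal A)u_n,u_n\big\rangle-Cn^{1/2}\|u_n\|^2 .
\end{equation}
The zero of $U$ is at distance $O(1/m)$ from $x_*$. At that point $\mathcal A$ differs by at most $d+O(1/m)$ from a Hermitian matrix with eigenvalues $-2\mu,0,2\mu$. For this matrix, the oscillator in Lemma \ref{IMS} has lowest eigenvalue $-\Gamma+O(1/m)$ and gap at least $8d-O(1/m)$.

If $n\ge2m$, then $n\delta\ge2\Gamma-2d$, and Lemma \ref{IMS} gives
\[
Q_n\ge n\big(\Gamma-3d-o(1)\big)\|u_n\|^2 .
\]
Now let $n=m$ and $u\perp u_*$. The even section $u_m$ is orthogonal to the odd ground state. By the symmetry $\iota$, its product with the even ground state is real, so this product vanishes too. Moving the centre of the Gaussians by $O(1/m)$ changes them by $o(1)$ in $L^2$. Hence
\[
Q_m\ge m\big(8d-2d-o(1)\big)\|u_m\|^2 .
\]
In both cases $Q_n\ge\frac12dn\|u_n\|^2$. Combining this with \eqref{Gar}, we get
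\begin{equation}\label{coer}
\langle Pu,u\rangle\gtrsim\|Du\|^2+\delta\|\partial_\phi u\|^2+m\|u\|^2\qquad(u\perp u_*).
\end{equation}

\emph{Step 2: weighted estimates.}
For large $N$ the spaces $\mathbb X^j_m$, $j\ge1$, embed in $H^1$. By \eqref{coer} and the Lax--Milgram lemma, the equation $Pu'-\sigma u_*=f$ has a unique solution with $u'\in H^1\cap u_*^\perp$.

For a large constant $C_1$, \eqref{Gar} shows that $P+C_1m\kappa$ is coercive on all modes $|n|\ge m$, without any symmetry or orthogonality condition. Fix a point of $\mathcal N$, let $\mathcal O$ be its orbit under $\partial_\tau,\partial_\phi$, and consider the weight
\[
\rho^{-N}e^{-C_2\operatorname{dist}(\cdot,\mathcal O)}.
\]
We take $C_2$ large compared with $N\sup|D\log\rho|$ and with the volume growth rate. Conjugation by this weight changes only $\mathcal C_0$ and $\mathcal C_1$, by amounts independent of $m$ and $\mathcal O$. So it preserves coercivity for large $m$. We apply this to
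\[
(P+C_1m\kappa)u'=f+\sigma u_*+C_1m\kappa u' .
\]
The length of $\mathcal O$ enters both sides in the same way. We find that the $L^2$ norm of $u'$ on each unit ball is at most $C_m\rho^N\|f\|_{\mathbb X_m^{k-2}}$. Interior Schauder estimates now give $u'\in\mathbb X^k_m$.

\emph{Step 3: the multiplier.}
On the Gaussian $u_*$, multiplication by $x_j$ gains a factor $m^{-1/2}$ and $D$ costs a factor $m^{1/2}$. Taylor expansion of \eqref{P} at $(x_*,\Omega_*)$ gives
\[
\|Pu_*-m(m\delta-\Gamma)u_*\|\lesssim m^{1/2},\qquad\|P^*u_*\|\lesssim m .
\]
By \eqref{coer}, $m\|u_1\|^2\lesssim|\langle Pu_*,u_1\rangle|\lesssim m^{1/2}\|u_1\|$. The formula $\sigma_1=\langle Pu_*,u_*\rangle+\langle u_1,P^*u_*\rangle$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\emph{Step 1: solution of \eqref{sys}.}
Put $u=\varepsilon u_*+u'$ with $u'\perp u_*$, and consider
\[
\mathcal F(\Omega,\mathsf f,u)=\sigma u_*,\qquad \mathsf f+\mathcal S(\Omega,\mathsf f,u)=0 .
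\]
By Lemma \ref{smooth} and Proposition \ref{spec}, the derivative in $(u',\sigma,\mathsf f)$ at the origin is block diagonal and invertible. The implicit function theorem gives a solution, continuous in $\Omega\in I_m$, with
\[
u=\varepsilon(u_*+u_1)+O_m(\varepsilon^2),\qquad \mathsf f=O_m(\varepsilon^2),\qquad
\sigma=\varepsilon\sigma_1+O_m(\varepsilon^2).
\]
At the two ends of $I_m$ we have $\sigma_1=\pm md+O(m^{1/2})$. So for each small $\varepsilon$ there is $\Omega\in I_m$ with $\sigma=0$, and it satisfies $m\delta(\Omega)=\Gamma+O(m^{-1/2})$. We fix this $\Omega$. Then \eqref{sys} holds, and so does (3), with $c(M)=\Gamma/|\delta'(\Omega_*)|$.

\emph{Step 2: the remaining mean equations.}
Write the Euler--Lagrange expression of $I$ for the three-metric as $\mathcal R'-\frac12(\tr\mathcal R')\mathfrak g$. By \eqref{sys}, $\mathcal R'_{tt}=\mathcal R'_{ss}=0$, and the expressions for $X,\chi,\eta,\varpi,h,b$ vanish. The action \eqref{act} is invariant under diffeomorphisms of the strip acting on all the fields, and these preserve the condition of mean zero. Hence $\mathcal R'-\frac12(\tr\mathcal R')\mathfrak g$ is divergence free. As in Lemma \ref{smooth}, $\mathcal R'-\mathcal R=O(\rho^N)$. Lemma \ref{bianchi} therefore applies. In particular $I$ is stationary under all compactly supported variations of the mean field and the wave.

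\emph{Step 3: the gauge terms vanish.}
Let $Z$ be a vector field and $f$ a function, both compactly supported, $m$-fold symmetric and of mean zero. Consider the variation $(\mathcal L_Zg,\ i_ZF+df)$ of $(g,\bar A+b)$, split into its mean and the rest. The first integral in \eqref{act} is invariant under it, so by Step 2 the second integral is stationary. The mean of the variation equals that of $(\mathcal L_Zh,i_Zdb)$, whose coefficients are $O_m(\varepsilon)$. After one integration by parts we obtain
\begin{equation}\label{FP}
\Big|\int\Big(V\cdot(\Box Z+\Ric Z)+4V'\big(\Box f+\dv i_ZF_0\big)\Big)dv_{g_0}\Big|
\le C_m\varepsilon\,\|\mathbf V\|_{H^1}\|\mathbf Z\|_{H^1}.
\end{equation}
Here the operators are those of $g_0$, and
\[
\mathbf V=(\sqrt{X_0}\,V,\ X_0V'),\qquad \mathbf Z=(\sqrt{X_0}\,Z,\ f).
\]
Since $\mathcal N$ is complete and $\{s=0\}$ has codimension two, \eqref{FP} extends to all $\mathbf Z\in H^1$ with the same symmetry.

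In these variables the left side pairs $\mathbf V$ with $P'\mathbf Z$ through a smooth, uniformly nondegenerate bilinear form, where $P'$ has the form \eqref{P}. Its matrix $\mathcal B'_*$ is block triangular. The diagonal blocks are a multiple of the action of $\nabla K$, and zero. So $\mathcal B'_*$ is nilpotent, and we can choose a fibre metric in which its norm is at most $d$. By \eqref{Gar} and Lemma \ref{IMS}, the contribution of the mode $n$ is at least $n(\lambda_1+\lambda_2-d-o(1))$ times its squared norm. Hence $P':H^1\to H^{-1}$ is an isomorphism for large $m$.

Now \eqref{FP} gives $\|\mathbf V\|_{H^1}\le C_m\varepsilon\|\mathbf V\|_{H^1}$, so $V=V'=0$. The second integral in \eqref{act} is quadratic in $(V,V')$, so its first variation vanishes. Thus the first integral is stationary, and $(g,F)$ solves \eqref{EM} off the axis.

\emph{Step 4: regularity and causal structure.}
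By the formulas in the proof of Proposition \ref{axi}, the functions
\[
\frac X\Sn,\quad \frac{e^{2\nu}}\Sn,\quad \frac W{\sin\theta},\quad \varpi,\quad
\frac{(\chi_s,e_s)}{\Sn},\quad\frac{(\chi_\theta,e_\theta)}{\sin\theta}
\]
are even across the axis and of class $C^{k-2}$. The conditions \eqref{reg} hold by Step 2. The wave vanishes on the axis to an order which is large with $N$. At $s=0$ all fields have the parities described in Section \ref{s31}. By Whitney's theorem \cite{Whi}, an even $C^{2j}$ function of one variable is a $C^j$ function of its square, also in the presence of parameters. Hence, if $k$ is large in terms of $J$, the fields are $C^J$ across the axis, and $C^J$ up to the boundary in the coordinates $se^{\pm t}$. In these coordinates $K$ is a boost. This proves (b) of Definition \ref{def}. Property (c) follows from Lemma \ref{bianchi} and $u=O(\rho^N)$.

The components of $(g-g_0)/X_0$ in the coframe $\vartheta$ are $O_m(\varepsilon)$. Since $1-v_0^2\ge\delta>0$, the field $K$ is timelike for $s>0$. Also $dt$ is timelike, and $|ds/dt|\lesssim\tanh s$ along causal curves. So a causal curve cannot reach $s=0$ or $s=\infty$ in finite time $t$, which proves (a). The twist of $K$ for $g_0$ does not vanish identically, because $g_{0,tt}/g_{0,t\phi}$ is not constant near $x_*$. This persists for small $\varepsilon$, and (1) follows.

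\emph{Step 5: every Killing field commutes with $K$.}
A Killing field is determined by its one-jet at any point. By Killing transport this includes points of the bifurcation sphere. There $K=0$, and $\operatorname{ad}_K$ acts on one-jets as a unit boost. So $\operatorname{ad}_K$ is diagonalizable, with eigenvalues in $\{0,\pm1\}$.

On the other hand, $W_0=4M(1+O(M^2))\,\varkappa\sinh s\sin\theta$. So at $(r,z)=(1,0)$ the orthonormal components of $K$ and $\nabla K$ are $O(M)$, while the curvature is bounded independently of $M$. The action of $\operatorname{ad}_K$ on one-jets at that point therefore has eigenvalues $O(M)$. For small $M$ we conclude that $\operatorname{ad}_K=0$.

\emph{Step 6: there is no second Killing field.}
We first determine the local $t$-independent Killing fields of $g_0$. They preserve $g_0(K,K)$ and $|\Ric(g_0)|$. Up to constant factors and errors $O(M^2)$ in $C^1_{\rm loc}(\{r>0\})$, these two functions are
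\[
(1+r^2)^2\Big(1-\frac{2M}R\Big)-\frac{\Omega^2r^2}{(1+r^2)^2},\qquad
\frac{1-2Mr^2/R^3}{(1+r^2)^4}.
\]
At $z=1$ their Jacobian is $M(16r+O(r^3))+O(M^2)$, which is nonzero for a fixed small $r$ and small $M$. By analyticity they are independent on a dense set. So such a Killing field has the form $c_1\partial_t+c_2\partial_\phi$, and the Killing equation forces $c_1,c_2$ to be constant.

Let $\mathcal U$ be the product of $S^1_\phi$ with a disc containing the support of $\kappa$. By Korn's inequality, every $t$-independent vector field on $\mathcal U$ can be written as
\begin{equation}\label{Korn}
Z=c_1K+c_2\partial_\phi+Z',\qquad\|Z'\|_{H^1(\mathcal U)}\le C\|\mathcal L_Zg_0\|_{L^2(\mathcal U)},
\end{equation}
with $C$ independent of $m$.

Let $Z$ be a Killing field of $g$. By Step 5 it is independent of $t$, and after subtracting a multiple of $K$ we may assume $c_1=0$. Since $\mathcal L_Zg_0=-\mathcal L_Z(g-g_0)$, we get $\|Z'\|_{H^1}\le C_m\varepsilon|c_2|$. If $c_2=0$, then $Z$ vanishes on $\mathcal U$ and hence everywhere. Otherwise we normalize $c_2=1$, and the Killing equation becomes
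\begin{equation}\label{gauge}
\partial_\phi h+\mathcal L_{Z'}g_0=O_m(\varepsilon^2)\qquad\text{in }L^2(\mathcal U).
\end{equation}
Let $Z'_m$ be the part of $Z'$ with Fourier modes $\pm m$. Then \eqref{Korn} and \eqref{gauge} give $\|Z'_m\|\lesssim m\varepsilon$.

Let $\Theta$ be the $(s,\theta)$ block of the $h$-part of $m^{-1}\partial_\phi u_*$. By Lemma \ref{mix}, $\|\Theta\|\simeq1$. The contraction of $\Theta$ with $d\phi$ is zero, so $\|\dv_{g_0}\Theta\|\lesssim m^{1/2}$. Since $\|u_1\|\lesssim m^{-1/2}$, we find
\[
\int\partial_\phi h\cdot\Theta\,dv_{g_0}\gtrsim m\varepsilon .
\]
To estimate the other term in \eqref{gauge}, we use the full strength of \eqref{Korn}, which gives $m\|Z'_m\|=\|\partial_\phi Z'_m\|\lesssim m\varepsilon$. Thus $\|Z'_m\|\lesssim\varepsilon$, and
\[
\Big|\int\mathcal L_{Z'}g_0\cdot\Theta\,dv_{g_0}\Big|\lesssim\|Z'_m\|\,\|\dv_{g_0}\Theta\|\lesssim m^{1/2}\varepsilon .
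\]
For large $m$ and small $\varepsilon$ this contradicts \eqref{gauge}. Hence (2) holds, and the theorem is proved. \qed

\appendix

\section{A localization estimate}

The following is the lower bound in the harmonic approximation of \cite{Sim}, with a matrix term added. Sections and coefficients are invariant under $\partial_\tau$ and $\partial_\phi$.

\begin{lemma}\label{IMS}
Let $U\ge0$ vanish at one interior point of the strip and have positive infimum outside each neighbourhood of it. Assume that $U=\lambda_1^2x_1^2+\lambda_2^2x_2^2+O(|x|^3)$, with $\lambda_j>0$, in coordinates that are orthonormal at that point. Let $\mathcal A$ be bounded, Lipschitz and Hermitian. Let $e_1<e_2$ be the two lowest distinct eigenvalues of
\[
-\Delta_y+\lambda_1^2y_1^2+\lambda_2^2y_2^2+\mathcal A(0),
\]
and let $\Pi_n$ be the projection onto its ground states, rescaled by $y=\sqrt n\,x$ and cut off. Then, as $n\to\infty$,
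\[
(1-n^{-1/2})\|Du\|^2+\langle(n^2U+n\mathcal A)u,u\rangle
\ge n(e_2-o(1))\|u\|^2-n(e_2-e_1)\|\Pi_nu\|^2 .
\]
The error is uniform over families for which the hypotheses hold uniformly.
\end{lemma}

\begin{proof}
Take cut-offs with $\kappa_1^2+\kappa_2^2=1$, where $\kappa_1=1$ for $|x|\le n^{-2/5}$ and $\kappa_1=0$ for $|x|\ge2n^{-2/5}$. Then
\[
\|Du\|^2=\|D(\kappa_1u)\|^2+\|D(\kappa_2u)\|^2+O(n^{4/5})\|u\|^2 .
\]
On the support of $\kappa_2$ we have $n^2U+n\mathcal A\ge cn^{6/5}$. On the support of $\kappa_1$ we freeze the metric, the measure and $\mathcal A$, drop the connection coefficients, and replace $U$ by its quadratic part. This costs a factor $1-o(1)$ in the gradient term and an error $o(n)\|u\|^2$. The spectral theorem for the oscillator bounds what remains. Multiplication by $\kappa_1$ changes the normalized ground states by $o(1)$, and the estimate follows.
\end{proof}

\section{H\"older estimates for some singular operators}

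\begin{lemma}\label{polar}
Let $|j|\le2\le k$. The function $f(s,y)e^{ij\tau}$ is $C^{k,\alpha}$ near $s=0$ in Cartesian coordinates if and only if $f=O(s^{|j|})$ and $f$ has a $C^{k,\alpha}$ extension of parity $(-1)^j$ in $s$. The norms are equivalent. The same holds in any dimension for $f(|x|,y)$, with $j=0$, and for $f(|x|,y)x_i/|x|$, with $j=1$.
\end{lemma}

\begin{proof}
Under either condition, the Taylor polynomial of $f$ of degree $k$ at a point $(0,y_0)$ is a combination of monomials $s^{|j|+2l}(y-y_0)^\beta$. After multiplication by the angular factor these are polynomials in Cartesian coordinates. Consider the ball of radius $s_0/2$ around $(s_0,y_0)$. There the remainder has derivatives of order $l\le k$ bounded by $Cs_0^{k+\alpha-l}$, and its $k$-th derivatives have bounded H\"older seminorm. On such balls these bounds are equivalent in polar and Cartesian coordinates, and they characterize $C^{k,\alpha}$.
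\end{proof}

\begin{lemma}\label{lin}
Let $k\ge6$.
\begin{itemize}
\item[(1)] $L_{2,2}:\HH^k_*\to\HH^{k-2}_*$ is an isomorphism.
\item[(2)] $L_{-1,1}$ has a bounded right inverse $\mathring\HH^{k-2}_*\to\mathring\HH^k$.
\item[(3)] There is a bounded linear map $\HH^{k-2}_{\rm odd}\to(1+s^2)^{1/2}\HH^k_{\rm odd}$, $f\mapsto\varphi$, such that $\dv(\rho^Nd\varphi)=\rho^Nf$.
\end{itemize}
\end{lemma}

\begin{proof}
In each case we lift the operator to an elliptic operator with smooth coefficients, using Lemma \ref{polar}. We solve Dirichlet problems on $\{s\le s_1\}$, bound the solutions by a supersolution, apply Schauder estimates, and let $s_1\to\infty$.

(1) The supersolution, which also gives uniqueness, is provided by
\begin{equation}\label{bar}
L_{p,d}(\cosh s)^{-1/2}\le-\tfrac14(\cosh s)^{-1/2}\qquad(p\ge1).
\end{equation}

(2) Write $\gamma=\tilde\gamma\sinh^2s$. Then $L_{-1,1}\gamma=f$ becomes $(L_{3,1}+2)\tilde\gamma=f/\sinh^2s$ on $\mathbb H^4\times S^2$. We have
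\[
L_{-1,1}\big(1-(\cosh s)^{-1/2}\big)=-\tfrac34\tanh^2s\,(\cosh s)^{-1/2}.
\]
After division by $\sinh^2s$ this gives a positive supersolution. So we obtain a bounded solution $\gamma$, with the required estimates for $s\ge1$.

Near $s=0$ we have $f/\sinh^2s\in C^{k-4,\alpha}$, hence $\tilde\gamma\in C^{k-2,\alpha}$. Let $x_i$ be normal coordinates on $\mathbb H^4$. By Lemma \ref{polar}, $x_if/\sinh^2s\in C^{k-3,\alpha}$, so the equation for $x_i\tilde\gamma$ gives $x_i\tilde\gamma\in C^{k-1,\alpha}$. The equation for $|x|^2\tilde\gamma$ then has right side in $C^{k-2,\alpha}$. Thus $\gamma\in C^{k,\alpha}$.

(3) The equation is $\varphi_{ss}-N\tanh s\,\varphi_s+\Delta_{S^{N+1}}\varphi=f$. We solve it for $s>0$ with $\varphi|_{s=0}=0$ and extend the solution as an odd function. A supersolution is the function that vanishes at $s=0$ and has the bounded derivative $\cosh^Ns\int_s^\infty\cosh^{-N}\sigma\,d\sigma$.
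\end{proof}

\end{document}
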